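\documentclass[12pt]{article}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention}{Convention}
\newenvironment{cproof}{\begin{proof}[Proof of the claim]}{\end{proof}}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\UU}{\mathbb U}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
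\newcommand{\FF}{\mathcal F}
\newcommand{\YY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\inv}{^{-1}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\defin}[1]{\textbf{\textit{#1}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PGammaL}{\mathrm{P\Gamma L}}
\newcommand{\Proj}{\mathrm P}

\title{Stabilizer rigidity for Roelcke precompact non-archimedean Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Roelcke precompact non-archimedean Polish groups, and in particular the closed oligomorphic groups, whose ergodic probability measure preserving actions are all essentially free or essentially transitive. There are only three obstructions, up to finite index: non-cocompact normal subgroups, the group $S_\infty$, and the groups $\PGL_\infty(\F_q)$. Jahel and Joseph had proved the dichotomy for oligomorphic groups with no algebraicity and weak elimination of imaginaries. Our main step holds for every group in the class and every action: almost every stabilizer has finite covolume in the intersection of the open subgroups that contain it. We also prove that, in the absence of the first obstruction, every ergodic invariant random subgroup is concentrated on a conjugacy class.
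\end{abstract}

\noindent\textbf{MSC:} Primary: 37A15, 22F50. Secondary: 03C15, 03C45, 60G09.\\
\textbf{Keywords:} Measure-preserving actions, oligomorphic groups, stabilizer rigidity, invariant random subgroups, strongly minimal sets.

\tableofcontents

\section{Introduction}

A p.m.p.\ action $G\actson(X,\mu)$ of a Polish group is a Borel action on a standard Borel space, together with an invariant probability measure. It is ergodic if the only sets that are invariant up to measure zero are null or conull. It is \defin{essentially free} if $\Stab(x)$ is trivial for almost every $x$, and \defin{essentially transitive} if some orbit is conull. Stuck and Zimmer \cite{SZ} proved that the ergodic actions of a higher rank simple Lie group with trivial center are all of one of these two kinds. Their theorem for lattices strengthens the normal subgroup theorem of Margulis, and one may ask in general how far such a dichotomy is from being a statement about normal subgroups.

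Outside the locally compact world, the first result of this type is due to Jahel and Joseph \cite[Thm.~1.1]{JJ}. They established the dichotomy for the transitive, proper, closed subgroups of $\Sym(\Omega)$ that are oligomorphic, have no algebraicity and weakly eliminate imaginaries. They also observed that it fails for $\Sym(\Omega)$ itself. Barritault, Jahel and Joseph \cite{BJJ} then treated the class of dissociated permutation groups. These need not be oligomorphic, but they still have no algebraicity and weakly eliminate imaginaries. This excludes basic oligomorphic groups such as the homeomorphism group of the Cantor space and the infinite-dimensional classical groups over finite fields.

We remove both assumptions and obtain a necessary and sufficient condition. A Polish group is non-archimedean if its open subgroups form a basis at the identity. Such a group is \defin{Roelcke precompact} if every open subgroup has finitely many double cosets. All closed oligomorphic groups are of this kind \cite[Thm.~2.4]{Ts}. We say that $G$ has the \defin{normal subgroup property} if, for every open subgroup $G_1\leq G$ of finite index, every nontrivial closed normal subgroup of $G_1$ is cocompact in $G_1$.

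\begin{theorem}\label{thm.main}
Let $G$ be a Roelcke precompact non-archimedean Polish group. The following are equivalent.
\begin{enumerate}
\item Every p.m.p.\ ergodic action of $G$ is essentially free or essentially transitive.
\item $G$ has the normal subgroup property, and no open subgroup of finite index of $G$ is isomorphic to $S_\infty$ or to $\PGL_\infty(\F_q)$ for a prime power $q$.
\end{enumerate}
\end{theorem}

Here $S_\infty=\Sym(\N)$, and $\PGL_\infty(\F_q)$ is the full projective linear group of an $\F_q$-vector space of countably infinite dimension. Both carry the topology of pointwise convergence. An infinite topologically simple group has no proper open subgroup of finite index, so the following is a special case.

\begin{corollary}\label{cor.simple}
Let $G$ be a topologically simple, Roelcke precompact, non-archimedean Polish group. Every p.m.p.\ ergodic action of $G$ is essentially free or essentially transitive, except precisely when $G$ is isomorphic to $S_\infty$ or to some $\PGL_\infty(\F_q)$.
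\end{corollary}

This contains \cite[Thm.~1.1]{JJ}, see Example \ref{ex.JJ}. It also applies to the automorphism group of any unstable $\aleph_0$-categorical structure as soon as this group is topologically simple, for instance to $\mathrm{Homeo}(2^\N)$ and $\mathrm{Sp}_\infty(\F_2)$, see Example \ref{ex.new}.

\begin{remark}
The results of \cite{BJJ} and \cite[Thm.~1.4]{JJ} also apply to some groups that are not Roelcke precompact. We say nothing new about those groups.
\end{remark}

When the dichotomy fails, a relative version of it survives. The \defin{envelope} of a subgroup $H\leq G$ is the intersection $\Env(H)$ of the open subgroups of $G$ that contain $H$. A closed subgroup $H$ of a Polish group $L$ has \defin{finite covolume} in $L$ if $L/H$ carries an $L$-invariant Borel probability measure. The next theorem makes no assumption on normal subgroups, and none on the action.

\begin{theorem}\label{thm.envelope}
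Let $G$ be a Roelcke precompact non-archimedean Polish group and let $G\actson(X,\mu)$ be a p.m.p.\ action. Then $\Stab(x)$ has finite covolume in its envelope for $\mu$-a.e.\ $x$.

More precisely, there is a measurable family of probability measures $(\mu_x)_{x\in X}$ with $\mu=\int\mu_x\,d\mu(x)$ such that, for $\mu$-a.e.\ $x$, the measure $\mu_x$ is invariant under $\Env(\Stab(x))$ and concentrated on the orbit $\Env(\Stab(x))\cdot x$.
\end{theorem}

The envelope cannot be replaced by a substantially larger group. Indeed, if $H$ has finite covolume in $L\leq G$, then every open subgroup containing $H$ contains a finite index subgroup of $L$.

\begin{corollary}\label{cor.transitive}
A p.m.p.\ ergodic action of a Roelcke precompact non-archimedean Polish group is essentially transitive if and only if almost every stabilizer is contained in no open subgroup of infinite index.
\end{corollary}

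An \defin{invariant random subgroup} (IRS) of $G$ is a conjugation invariant probability measure on the space $\Sub(G)$ of closed subgroups, with its Effros Borel structure. For IRSs the exceptional groups disappear. The following extends \cite[Thm.~1.7]{JJ}.

\begin{theorem}\label{thm.IRS}
Let $G$ be a Roelcke precompact non-archimedean Polish group with the normal subgroup property. Then every ergodic IRS of $G$ is concentrated on a conjugacy class.
\end{theorem}

Let us describe the proofs and their sources. We rely on the conditional independence theorem of Jahel and Tsankov \cite{JT}, which comes from Tsankov's classification of unitary representations \cite{Ts}. From \cite{JJ}, which builds on \cite{AFKP}, we take the idea that the absence of fixed points makes types atomic, and that atomic types allow a back-and-forth. We also use random labels on the orbits of a stabilizer. They serve in \cite{JJ} to realize IRSs, in the spirit of \cite{AGV}, and here they replace infinitary logic.

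There are two new steps. First, we compute the conditional expectation with respect to everything that is attached to the fixed points of the stabilizer (Lemma \ref{lem.formula}). This gives Theorem \ref{thm.envelope}. Second, we consider a minimal orbit of imaginaries in which the stabilizer fixes some points and moves others, and we show that it is a strictly minimal set (Proposition \ref{prop.minimal}). This step uses the labels as in Aldous's proof of Kingman's paintbox theorem \cite[\S11]{Al}. The classification of strictly minimal sets by Zilber, Cherlin and Mills then produces the exceptional groups.

\begin{convention}
From now on, $G$ is a Roelcke precompact non-archimedean Polish group. Isomorphisms are isomorphisms of topological groups. We write $\VV$ for a vector space of countably infinite dimension over $\F_q$, and $\Proj(\VV)$ for its projective space.
\end{convention}

\section{Imaginaries and conditional independence}

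\subsection{Algebraic closure}

For open subgroups $U,V\leq G$, the set $U\backslash G/V$ is finite. So open subgroups of $G$ are Roelcke precompact, each of them lies in only finitely many subgroups, and there are countably many of them.

Let $\I$ be the countable $G$-set obtained from the disjoint union of the sets $G/V$, for $V$ an open subgroup, by closing under the formation of finite tuples and finite sets. Its elements are called \defin{imaginaries}. The stabilizers $G_a$ of imaginaries are exactly the open subgroups of $G$. For a subgroup $L\leq G$, we write $\Fix(L)$ for the set of imaginaries fixed by $L$, and $\Alg(L)$ for the set of those with a finite $L$-orbit. Thus $\Env(L)$ is the pointwise stabilizer of $\Fix(L)$.

The algebraic closure of $a\in\I$ is $\acl(a)\coloneqq\Alg(G_a)$. It meets each $G$-orbit in a finite set. The set $\Alg(L)$ is stable under forming tuples, and it contains $\acl(a)$ whenever it contains $a$. We call \defin{closed} the sets of the form $\acl(a)$. The pointwise stabilizer of a closed set $C$ is denoted by $G_{(C)}$. The smallest closed set is $\acl(\emptyset)$, and its pointwise stabilizer is denoted by $G^\circ$.

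The lemmas of this section are essentially known, see \cite{BY,ET,Ts}. We prove them in the form that we need.

\begin{lemma}\label{lem.open}
Let $\varphi\colon G\to L$ be a continuous homomorphism to a Polish group, with dense image. Assume that for every open subgroup $V\leq G$, the group $\overline{\varphi(V)}$ is an intersection of open subgroups of $L$. Then $\varphi$ is surjective and open.
\end{lemma}

\begin{proof}
By density, an open subgroup of $L$ is determined by its preimage. So only finitely many of them contain $\varphi(V)$, and $\overline{\varphi(V)}$ is open. If countably many closed sets cover $\varphi(G)$, the preimage of one of them contains a coset $gV$ by Baire's theorem, so this closed set has nonempty interior. Hence $\varphi(G)$ is a nonmeager analytic subgroup. By Pettis's theorem it is open, so it equals $L$. A continuous surjective homomorphism between Polish groups is open.
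\end{proof}

\begin{lemma}\label{lem.closed}
Let $c\in\I$ and $C=\acl(c)$.
\begin{enumerate}
\item $G_{(C)}$ is a cocompact closed normal subgroup of $G_c$. For every open subgroup $V\leq G_c$, the group $G_{(C)}V$ has finite index in $G_c$.
\item $G_{(C)}$ has finitely many orbits on each $G$-orbit in $\I$, and $\Alg(G_{(C)})=C$.
\item $C$ contains finitely many closed sets, and $C\cap\Alg(L)$ is closed for every subgroup $L\leq G$. In particular, the intersection of two closed sets is closed.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G_{(C)}$ is the intersection of the open subgroups of finite index of $G_c$. It is therefore the kernel of the map from $G_c$ to the inverse limit of its finite discrete quotients. Lemma \ref{lem.open} applies to this map, which proves (i).

By (i), each $G_c$-orbit splits into finitely many $G_{(C)}$-orbits, all of the same cardinality. This proves (ii).

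For $b\in C$, the set $G_b\cdot c$ is a union of $G_{(C)}$-orbits in $G\cdot c$, so there are finitely many possibilities for it. If $b,b'\in C$ satisfy $G_b\cdot c=G_{b'}\cdot c$, then $G_{b'}\subseteq G_cG_b$. So $G_{b'}\cdot b\subseteq G_c\cdot b$ is finite, and by symmetry $\acl(b)=\acl(b')$. This proves the first assertion of (iii). Finally, $C\cap\Alg(L)$ is a directed union of closed subsets of $C$, so it is one of them.
\end{proof}

Recall Neumann's lemma \cite[\S4.2]{Ho}: if $S,T$ are finite subsets of an $L$-set and every point of $T$ has an infinite orbit, then $lT\cap S=\emptyset$ for some $l\in L$.

\begin{lemma}\label{lem.neumann}
For every subgroup $L\leq G$ and all $a,b\in\I$, there is $l\in L$ such that $\acl(la)\cap\acl(b)\subseteq\Alg(L)$.
\end{lemma}

\begin{proof}
For each closed set $B\subseteq\acl(a)$ that is not contained in $\Alg(L)$, choose $t_B$ with $\acl(t_B)=B$. These elements form a finite set $T$ and have infinite $L$-orbits. The set $S=\acl(b)\cap G\cdot T$ is finite. Take $l\in L$ with $lT\cap S=\emptyset$. The closed set $B=\acl(a)\cap\acl(l\inv b)$ contains no element of $T$. So $B$, and hence $lB$, is contained in $\Alg(L)$.
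\end{proof}

\subsection{Conditional independence}

Given a p.m.p.\ action of $G$ and a closed set $C$, let $\FF_C$ be the $\sigma$-algebra of measurable sets that are $G_{(C)}$-invariant up to measure zero. A $G_a$-invariant function is $\FF_{\acl(a)}$-measurable.

\begin{theorem}[Jahel--Tsankov {\cite[Thm.~3.4]{JT}}]\label{thm.JT}
For every p.m.p.\ action of $G$ and all closed sets $B,C$, the $\sigma$-algebras $\FF_B$ and $\FF_C$ are conditionally independent over $\FF_{B\cap C}$.
\end{theorem}

This is stated in \cite{JT} for oligomorphic groups, and the proof is the same in our setting. By \cite[Thm.~4.2]{Ts}, every unitary representation of $G$ embeds in a multiple of $\ell^2(\I)$ (compare \cite[Fact~3.1]{JT}). By Lemma \ref{lem.closed} (ii), the projection $p_C$ onto the $G_{(C)}$-invariant vectors of $\ell^2(\I)$ is the multiplication by $\one_C$. So $p_Bp_C=p_{B\cap C}$ in every representation, and in the Koopman representation $p_C=\E(\,\cdot\mid\FF_C)$.

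We will repeatedly use that, in an infinite family of pairwise independent events of equal positive probability, infinitely many occur almost surely. This follows from Chebyshev's inequality.

\section{Labelled actions}\label{sec.labels}

\subsection{The labelled extension}

Let $G\actson(X,\mu)$ be a p.m.p.\ action. By \cite[Thm.~5.2.1]{BK}, we may assume that $X$ is Polish and that the action is continuous. For $a,b\in\I$, the set $\{x\colon b\in\Stab(x)\cdot a\}$ is analytic, hence measurable.

Let $Z=X\times[0,1]^\I$, with the diagonal action. The coordinates $\xi_a\colon Z\to[0,1]$ are called \defin{labels}. They satisfy $\xi_{ga}(gz)=\xi_a(z)$. We define an invariant probability measure $\nu$ on $Z$ as follows. Pick $x$ according to $\mu$, give independent uniform labels to the $\Stab(x)$-orbits in $\I$, and let each imaginary carry the label of its orbit. The invariant set
\[
Z_0=\{(x,\xi)\colon \forall a,b\in\I,\ \xi_a=\xi_b\Leftrightarrow b\in\Stab(x)\cdot a\}
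\]
is conull, and we only consider points of $Z_0$. For $z=(x,\xi)\in Z_0$, we set
\[
H_z\coloneqq\Stab(z)=\Stab(x),\qquad D(z)\coloneqq\Fix(H_z),\qquad A(z)\coloneqq\Alg(H_z).
\]

\subsection{Back-and-forth}

For an open subgroup $V$, let $\tau_V(z)\coloneqq\overline{Vz}$. This defines a $V$-invariant Borel map from $Z$ to the Effros space of closed subsets of $Z$, and it plays the role of a type. The countable set
\[
\Lambda_V(z)\coloneqq\{\tau_V(gz)\colon g\in G\}
\]
depends only on the orbit of $z$.

\begin{lemma}\label{lem.bf}
If $z,z'\in Z_0$ satisfy $\Lambda_V(z)=\Lambda_V(z')$ for all open subgroups $V$, then $z'\in Gz$.
\end{lemma}

\begin{proof}
We begin with an extension property.

\begin{claim*}
Let $w,w'\in Gz\cup Gz'$ satisfy $\tau_V(w)=\tau_V(w')$, and let $U\leq V$ be open. Then $\tau_U(vw)=\tau_U(w')$ for some $v\in V$.
\end{claim*}

\begin{cproof}
By assumption there is $g\in G$ with $\tau_U(gw)=\tau_U(w')$. Then $\tau_V(gw)=\tau_V(w')=\tau_V(w)$. Write $V=G_a$. The label $\xi_a$ is constant on $\tau_V(w)$, so $\xi_{g\inv a}(w)=\xi_a(gw)=\xi_a(w)$. Hence $g\inv a=ha$ for some $h\in H_w$, and $v=gh$ works.
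\end{cproof}

Call a coset $Vg$ good if $\tau_V(gz)=\tau_V(z')$. The coset $G$ is good. Let $Vg$ be good and let $W$ be an open subgroup. The claim with $U=V\cap W$ gives a good coset $Uvg\subseteq Vg$, which lies in a right coset of $W$. Now take $U=V\cap gWg\inv$ and exchange the two points. The claim gives $v\in V$ with $\tau_U(vz')=\tau_U(gz)$. Then $(v\inv Uv)v\inv g\subseteq Vg$ is good, and it lies in the left coset $v\inv gW$.

Alternating these two steps, we obtain a decreasing sequence of good cosets $V_ng_n$ such that both $V_n$ and $g_n\inv V_ng_n$ shrink to the identity. The sequence $(g_n)$ is Cauchy for the two-sided uniformity, so it converges to some $g\in\bigcap_nV_ng_n$. Then $gz\in\overline{V_nz'}$ for all $n$, and $gz=z'$ by continuity of the action.
\end{proof}

\section{Stabilizers and their envelopes}

In this section we prove Theorem \ref{thm.envelope}, keeping the notation of Section \ref{sec.labels}.

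\subsection{Conditioning on the fixed imaginaries}

A measurable set $S\subseteq Z_0$ is \defin{positive} if there is $d\in\I$ such that $S$ is $G_d$-invariant up to measure zero and $d\in D(z)$ for all $z\in S$. Positive sets are stable under finite intersections, and $Z_0$ is positive. Let $\YY$ be the $\sigma$-algebra that they generate, and let $(\nu_z)_{z\in Z}$ be the conditional measures of $\nu$ given $\YY$.

A finite subset $O$ of a $G$-orbit in $\I$ is itself an imaginary, and the set
\[
S_O\coloneqq\{z\colon O\text{ is an orbit of }H_z\}
\]
is positive, with $d=O$. So the events $\{z\colon b\in A(z)\}$ belong to $\YY$.

Fix $a\in\I$ and a closed set $C=\acl(c)\subseteq\acl(a)$, and let
\[
E=E_{a,C}\coloneqq\{z\colon\acl(a)\cap A(z)=C\}.
\]
This set belongs to $\YY$ and is $G_{(a,c)}$-invariant. By Lemma \ref{lem.closed} (iii), the sets $E_{a,C}$ form a finite partition of $Z_0$ as $C$ varies. By Lemma \ref{lem.closed} (i), there is $e\in\I$ with $G_e=G_{(C)}G_{(a,c)}$, and $\acl(e)=C$. For a bounded $G_a$-invariant function $f$ on $Z$, let
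\[
f_e\coloneqq\frac{\E(f\one_E\mid\FF_C)}{\E(\one_E\mid\FF_C)},
\]
with the convention $0/0=0$. This function is bounded. It is $G_e$-invariant, since $G_{(a,c)}$ normalizes $G_{(C)}$ and preserves $f$ and $E$. So we may define $f_{ge}\coloneqq f_e\circ g\inv$ for $g\in G$, as an element of $L^\infty(\nu)$ that depends only on $ge$.

\begin{lemma}\label{lem.formula}
For almost every $z\in E$,
\[
\E(f\mid\YY)(z)=\frac1{|H_z\cdot e|}\sum_{e'\in H_z\cdot e}f_{e'}(z).
\]
\end{lemma}

\begin{proof}
The sets $S_O$ with $e\in O$ are disjoint and cover $E$. Fix such an $O$, and let $S\subseteq S_O$ be a positive set, witnessed by $d$. Replacing $d$ with $(d,O)$, we may assume that $G_d\leq G_O$, and hence that $C\subseteq\acl(d)$. We show that
\begin{equation}\label{eq.two}
\int_Sf\one_E\,d\nu=\int_Sf_e\one_E\,d\nu
\qquad\text{and}\qquad
\int_Sf_e\,d\nu=\int_S\frac1{|O|}\sum_{e'\in O}f_{e'}\,d\nu .
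\end{equation}

We have $\acl(d)\subseteq A(z)$ for $z\in S$. So either $S\cap E=\emptyset$, and the first equality is trivial, or $\acl(d)\cap\acl(a)=C$. In the latter case, note that $f\one_E$ and $f_e\one_E$ are $\FF_{\acl(a)}$-measurable and have the same conditional expectation given $\FF_C$. As $S\in\FF_{\acl(d)}$, the first equality follows from Theorem \ref{thm.JT}.

For the second equality, we may assume that $S$ is nonempty. Then $G_d$ contains $H_z$ for some $z\in S_O$, so $G_d$ is transitive on $O$. Since $G_d$ preserves $S$, the integral $\int_Sf_{e'}\,d\nu$ does not depend on $e'\in O$.

By the $\pi$-$\lambda$ theorem, \eqref{eq.two} holds for every $S\in\YY$ contained in $S_O$. Since $E\in\YY$, the first equality gives $\E(f\mid\YY)=\E(f_e\mid\YY)$ on $E\cap S_O$. The function $\sum_{e'\in O}f_{e'}$ is $G_O$-invariant, so its restriction to $S_O$ is $\YY$-measurable. The second equality therefore identifies $\E(f_e\mid\YY)$ on $S_O$.
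\end{proof}

\begin{proposition}\label{prop.invariant}
For almost every $z$, the measure $\nu_z$ is $\Env(H_z)$-invariant.
\end{proposition}

\begin{proof}
Let $f$ be a bounded $G_a$-invariant Borel function, and let $C,c,e$ be as above. For $g\in G$, apply Lemma \ref{lem.formula} to $f\circ g\inv$ with the data $ga,gC,gc,ge$. For almost every $z\in E_{ga,gC}$ we get
\begin{equation}\label{eq.translate}
\int f\circ g\inv\,d\nu_z=\frac1{|H_z\cdot ge|}\sum_{e'\in H_z\cdot ge}f_{e'}(z).
\end{equation}
This identity depends only on the coset $gG_{(a,c)}$. So outside a single null set it holds for all $C$ and all $g$.

Take $z$ outside this null set, let $C=\acl(a)\cap A(z)$, and let $g\in\Env(H_z)$. Every finite $H_z$-orbit is an element of $D(z)$, so $g$ maps it onto itself. It follows that $gA(z)=A(z)$, that $z\in E_{ga,gC}$, and that $H_z\cdot ge=H_z\cdot e$. By \eqref{eq.translate}, $\int f\circ g\inv\,d\nu_z=\int f\,d\nu_z$.

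The sets $VB$, where $V$ is an open subgroup and $B$ lies in a countable basis of $Z$, form a countable basis of $Z$. We conclude by letting $f$ range over the indicator functions of their finite intersections.
\end{proof}

\subsection{Finite covolume}

\begin{lemma}\label{lem.atoms}
Let $V$ be an open subgroup. For almost every $z$, the measure $(\tau_V)_*\nu_z$ is concentrated on $\Lambda_V(z)$.
\end{lemma}

\begin{proof}
Write $V=G_a$ and $\tau=\tau_V$, and fix $C,c,e,E$ as above. It suffices to treat $z\in E$. Let $(\nu^C_z)$ be the conditional measures given $\FF_C$, and let $\lambda_z=\tau_*\nu_z^C$. For $g\in G$, the random variable $\tau\circ g\inv$ depends only on $ga$ and is $G_{ga}$-invariant.

\begin{claim*}
For almost every $z\in E$, the point $\tau(z)$ is an atom of $\lambda_z$.
\end{claim*}

\begin{cproof}
For $z\in E$, the group $H_z\cap G_c$ has finite index in $H_z$. By Lemma \ref{lem.neumann}, it contains an element $h$ with $\acl(ha)\cap\acl(a)=C$. Of course $\tau(h\inv z)=\tau(z)$. So $E$ is covered by countably many events $\{\tau=\tau\circ g\inv\}$ with $\acl(ga)\cap\acl(a)=C$. For each of them, $\tau$ and $\tau\circ g\inv$ are conditionally independent over $\FF_C$. Now two independent random variables can agree, up to a null set, only at atoms of their laws.
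\end{cproof}

\begin{claim*}
For almost every $z$, every atom of $\lambda_z$ belongs to $\Lambda_V(z)$.
\end{claim*}

\begin{cproof}
By Lemmas \ref{lem.closed} (ii) and \ref{lem.neumann}, there are $g_1,g_2,\dots\in G_{(C)}$ with $\acl(g_ma)\cap\acl(g_na)=C$ for $m\neq n$. Given $\FF_C$, the variables $\tau\circ g_n\inv$ are pairwise independent. They all have conditional law $\lambda_z$, because $G_{(C)}$ acts trivially on $\FF_C$. So almost surely each atom of $\lambda_z$ is the value of one of them.
\end{cproof}

Let $\kappa_z$ be the law of $\tau$ under $\nu_z^C(\,\cdot\mid E)$, with $\kappa_z=0$ if $\nu^C_z(E)=0$. By the first claim, $\kappa_z$ is concentrated on the atoms of $\lambda_z$ for almost every $z$. By the second, it is concentrated on $\Lambda_V(z)$. For each $e'\in G\cdot e$ choose $g_{e'}\in G$ with $g_{e'}e=e'$. Apply Lemma \ref{lem.formula} to $f=\one_B\circ\tau$, for $B$ in a countable generating algebra. For almost every $z\in E$ we obtain
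\[
\tau_*\nu_z=\frac1{|H_z\cdot e|}\sum_{e'\in H_z\cdot e}\kappa_{g_{e'}\inv z}.
\]
As $\Lambda_V(g_{e'}\inv z)=\Lambda_V(z)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.envelope}]
Consider the measure $\rho=\int\delta_z\otimes\nu_z\,d\nu(z)=\int\nu_z\otimes\nu_z\,d\nu(z)$ on $Z\times Z$. It is symmetric and its marginals equal $\nu$. By Lemma \ref{lem.atoms}, $\rho$-a.e.\ pair $(z,z')$ satisfies $\tau_V(z')\in\Lambda_V(z)$ for all $V$. For such a pair and any $g\in G$,
\[
\tau_V(gz')=g\,\tau_{g\inv Vg}(z')\in g\,\Lambda_{g\inv Vg}(z)=\Lambda_V(z).
\]
So $\Lambda_V(z')\subseteq\Lambda_V(z)$, and by symmetry equality holds $\rho$-almost everywhere. Lemma \ref{lem.bf} gives $g\in G$ with $z'=gz$.

For $d\in\I$ and $B\subseteq[0,1]$ Borel, the set $\{z\colon d\in D(z),\ \xi_d(z)\in B\}$ is positive. So for $\rho$-a.e.\ pair, $\xi_d(z')=\xi_d(z)$ for all $d\in D(z)$. This reads $\xi_{g\inv d}(z)=\xi_d(z)$, which means that $g\inv d\in H_z\cdot d=\{d\}$. Hence $g\in\Env(H_z)$.

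Together with Proposition \ref{prop.invariant}, this shows that for almost every $z$, the measure $\nu_z$ is $\Env(H_z)$-invariant and concentrated on $\Env(H_z)\cdot z$. Let $\mu_x$ be the projection of $\nu_{(x,\xi)}$ to $X$, averaged over the labels $\xi$ given $x$. This family has the required properties. Finally, the orbit $\Env(\Stab(x))\cdot x$ is equivariantly Borel isomorphic to $\Env(\Stab(x))/\Stab(x)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.transitive}]
Suppose that the orbit of $x$ is conull and that $V\geq\Stab(x)$ is an open subgroup. Then the countable set $G/V$ carries an invariant probability measure, so it is finite.

Conversely, assume that almost every stabilizer lies in no open subgroup of infinite index. Then $G^\circ\leq\Env(\Stab(x))$ almost surely, so $\mu_x$ is $G^\circ$-invariant. The group $G/G^\circ$ is compact by Lemma \ref{lem.closed} (i). Using its Haar measure, set $\bar\mu_x=\int_{G/G^\circ}g_*\mu_x\,dg$. This is a $G$-invariant probability measure concentrated on $G\cdot x$, and $\int\bar\mu_x\,d\mu(x)=\mu$. For every measurable $S\subseteq X$, the invariant measure $\int_S\bar\mu_x\,d\mu(x)$ is dominated by $\mu$, so it equals $\mu(S)\mu$ by ergodicity. Hence $\bar\mu_x=\mu$ for almost every $x$, and the orbit of any such $x$ is conull.
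\end{proof}

\section{Rigidity for p.m.p.\ actions}

\subsection{Actions that are neither free nor transitive}

\begin{proof}[Proof of Theorem \ref{thm.main}, (i)$\Rightarrow$(ii)]
Let $G_1\leq G$ be open of finite index. Suppose that $G_1$ has an ergodic action on $Y$ with nontrivial stabilizers and null orbits. Then so does $G$, namely the induced action on $G\times_{G_1}Y$. We construct such an action of $G_1$ in each case where (ii) fails. In each case the orbits are null for the same reason: the set of values taken by a configuration is countable and constant along an orbit, and it almost surely differs from any given countable set.

Suppose that $N$ is a nontrivial closed normal subgroup of $G_1$ that is not cocompact. The non-archimedean Polish group $G_1/N$ is not compact, so $N$ lies in an open subgroup $V\leq G_1$ of infinite index. The Bernoulli shift on $([0,1],\mathrm{Leb})^{G_1/V}$ is ergodic by Neumann's lemma, and $N$ acts trivially on it.

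If $G_1=S_\infty$, we take the Bernoulli shift on $([0,1],\frac12\delta_0+\frac12\mathrm{Leb})^\N$, as in \cite{JJ}. Its stabilizers contain transpositions.

If $G_1=\PGL(\VV)$, pick $\ell$ in the compact dual space $\VV^*$ according to the Haar measure. Define $x\in[0,1]^{\Proj(\VV)}$ by giving independent uniform values to the points of $\Proj(\ker\ell)$ and the value $0$ to the other points. The law of $x$ is invariant. The restrictions of $x$ to two finite-dimensional subspaces with trivial intersection are independent, so the law of $x$ is ergodic. Finally, $x$ is fixed by the transvections $v\mapsto v+\ell(v)w$ with $w\in\ker\ell$.
\end{proof}

\subsection{Strictly minimal sets}

Let $\Delta\subseteq\I$ be an infinite $G^\circ$-orbit and let $G_\Delta$ be its setwise stabilizer. For $a\in\Delta$ we have $G_\Delta=G^\circ G_a$. In particular $G_\Delta$ is open, has finite index in $G$, and contains every element that fixes a point of $\Delta$. We say that $\Delta$ is \defin{strictly minimal} if $\acl(a)\cap\Delta=\{a\}$ for all $a\in\Delta$, and every subset of $\Delta$ that is invariant under an open subgroup of $G_\Delta$ is finite or cofinite.

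We need two results from model theory. The first is that a strongly minimal $\emptyset$-definable set $\Delta$, in any structure, is \emph{stably embedded}: every subset of $\Delta^n$ that is definable with parameters is definable with parameters from $\Delta$. Indeed, $\Delta^n$ has finite Morley rank, so a formula $\phi(x,y)$ with $x$ ranging over $\Delta^n$ is stable, and $\phi$-types are definable \cite[\S\S8.2--8.3]{TZ}. The second is the following classification.

\begin{theorem}[Zilber, Cherlin, Mills; see {\cite[Thm.~2.1]{CHL}} and \cite{Ev,Zi}]\label{thm.ZCM}
Let $\Delta$ be a countable $\aleph_0$-categorical strongly minimal structure in which the empty set and all singletons are algebraically closed, and let $L=\Aut(\Delta)$. Then one of the following holds:
\begin{itemize}
\item $L=\Sym(\Delta)$;
\item $\Delta=\Proj(\VV)$ and $\PGL(\VV)\leq L\leq\PGammaL(\VV)$, for some finite field;
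\item $\Delta=\VV$ and $\mathrm{AGL}(\VV)\leq L\leq\mathrm{A\Gamma L}(\VV)$, for some finite field.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem.image}
If $\Delta$ is strictly minimal, then the image of $\varphi\colon G_\Delta\to\Sym(\Delta)$ is one of the groups $L$ of Theorem \ref{thm.ZCM}, and $\varphi\colon G_\Delta\to L$ is open.
\end{lemma}

\begin{proof}
Let $L$ be the closure of the image, and let $V\leq G_\Delta$ be an open subgroup. Consider the structure with two sorts $\Delta$ and $G_\Delta/V$ and with all the $G_\Delta$-invariant relations. It is $\aleph_0$-categorical, hence $\aleph_0$-saturated. Its definable sets are invariant under open subgroups, so $\Delta$ is strongly minimal in it.

Let $R$ be a $V$-orbit in $\Delta^n$. It is definable from a parameter in $G_\Delta/V$. By stable embeddedness, it is definable from finitely many points of $\Delta$. So the setwise stabilizer of $R$ in $L$ is open. The group $\overline{\varphi(V)}$ is the intersection of these stabilizers, over all $n$ and all $R$. By Lemma \ref{lem.open}, $\varphi$ is open and has image $L$. It remains to apply Theorem \ref{thm.ZCM} to the structure induced on $\Delta$, whose automorphism group is $L$.
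\end{proof}

The next proposition is where strictly minimal sets appear. It makes no assumption on normal subgroups.

\begin{proposition}\label{prop.minimal}
Let $G\actson(X,\mu)$ be a p.m.p.\ ergodic action that is not essentially transitive. There is an infinite $G^\circ$-orbit $\Delta\subseteq\I$ such that, almost surely, every point of $\Delta$ with a finite $\Stab(x)$-orbit is fixed, and such that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item with positive probability, $\Stab(x)$ fixes $\Delta$ pointwise;
\item $\Delta$ is strictly minimal and, with positive probability, $\Stab(x)$ fixes infinitely many points of $\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the labelled extension $(Z,\nu)$. By Corollary \ref{cor.transitive}, there is $d\notin\acl(\emptyset)$ that belongs to $D(z)$ with positive probability. By Lemma \ref{lem.closed} (iii), we can choose a closed set $C=\acl(c)\subseteq\acl(d)$ that is minimal among closed sets different from $\acl(\emptyset)$. The setwise stabilizer of $C$ contains $G_c$ and preserves the finite set $C\cap G\cdot c$. So it is of the form $G_a$ with $\acl(a)=C$. Distinct points of $G\cdot a$ have distinct algebraic closures, so by minimality
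\begin{equation}\label{eq.disjoint}
\acl(b)\cap\acl(b')=\acl(\emptyset)\qquad\text{for all distinct }b,b'\in G\cdot a.
\end{equation}
Let $\Delta=G^\circ\cdot a$. It is infinite by Lemma \ref{lem.closed} (ii).

Let $O\subseteq G\cdot a$ be a finite set that contains $a$ and another point. By \eqref{eq.disjoint}, $O$ has infinitely many $G_a$-translates. The corresponding events $\{z\colon H_z\cdot a=gO\}$ are disjoint and have the same measure, so they are null. Thus $a\in A(z)$ almost surely implies $a\in D(z)$, and the same holds for every point of $\Delta$. Since $d\in D(z)$ implies $a\in A(z)$, we get that $a\in D(z)$ with positive probability.

Let $(P_w)$ be the conditional measures of $\nu$ given $\FF_{\acl(\emptyset)}$. By \eqref{eq.disjoint} and Theorem \ref{thm.JT}, for almost every $w$ the variables
\[
\big(\xi_b,\ \one_{\{b\in D(z)\}}\big),\qquad b\in\Delta,
\]
are pairwise independent under $P_w$. They are also identically distributed, because $G^\circ$ acts trivially on $\FF_{\acl(\emptyset)}$. Let $p(w)=P_w(a\in D(z))$. If $p=1$ on a set of positive measure, then (a) holds. Otherwise $0<p<1$ on a set of positive measure, and with positive probability $H_z$ fixes infinitely many points of $\Delta$. It remains to prove that $\Delta$ is strictly minimal in this case.

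Fix $P=P_w$ with the above properties, with $P(Z_0)=1$ and with $0<p(w)<1$. Since $p(w)>0$, we have:
\begin{equation}\label{eq.fixed}
\text{each infinite subset of $\Delta$ contains $P$-a.s.\ a point fixed by $H_z$.}
\end{equation}
In particular, $H_z\leq G_\Delta$ $P$-almost surely.

\begin{claim*}
If $Y_1,Y_2\subseteq\Delta$ are infinite, then $P$-a.s.\ some $H_z$-orbit meets both of them.
\end{claim*}

\begin{cproof}
Since $p(w)<1$, there is $b\in\Delta\setminus\{a\}$ with $P(\xi_a=\xi_b)>0$. As $\xi_a$ and $\xi_b$ are independent, their common law has an atom $t$. Almost surely both $Y_1$ and $Y_2$ contain a point with label $t$, and two such points lie in the same orbit.
\end{cproof}

Let $Y\subseteq\Delta$ be invariant under an open subgroup $V\leq G_\Delta$. Consider the subgroup
\[
W=\{g\in G_\Delta\colon gY\triangle Y\text{ is finite}\},
\]
which contains $V$. Let $gV$ be one of the countably many cosets in $G_\Delta\setminus W$. By \eqref{eq.fixed}, almost surely $H_z$ fixes a point of $gY\triangle Y$, and then no $h\in H_z$ satisfies $hY=gY$. So $H_z$ misses $gV$. Therefore $H_z\leq W$ $P$-almost surely.

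The function $g\mapsto|gY\triangle Y|$ is constant on the double cosets of $V$, so it is bounded on $W$. It follows that $W$ preserves a set $Y'$ with $Y\triangle Y'$ finite, a fact due to Brailovsky, Pasechnik and Praeger \cite{BPP}. Indeed, $W$ acts isometrically on the affine Hilbert space $\one_Y+\ell^2(\Delta)$ with a bounded orbit. It fixes the circumcenter $\psi$ of this orbit, and we can take $Y'=\{\psi>1/2\}$.

Thus $H_z$ preserves $Y'$ $P$-almost surely. By the claim, $Y'$ is finite or cofinite, and then so is $Y$. Together with \eqref{eq.disjoint}, this shows that $\Delta$ is strictly minimal.
\end{proof}

\subsection{Proof of the main theorem}

\begin{corollary}\label{cor.exception}
Assume that $G$ has the normal subgroup property, and let $G\actson(X,\mu)$ be a p.m.p.\ ergodic action that is neither essentially free nor essentially transitive. Then case (b) of Proposition \ref{prop.minimal} holds. Moreover, the action on $\Delta$ identifies the topological group $G_\Delta$ with $\Sym(\Delta)$, or with a group between $\PGL(\VV)$ and $\PGammaL(\VV)$ acting on $\Delta=\Proj(\VV)$.
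\end{corollary}

\begin{proof}
The kernel of $G_\Delta\actson\Delta$ is a closed normal subgroup of $G_\Delta$. It is not cocompact, since $\Delta$ is an infinite orbit, so it is trivial. In case (a), stabilizers would be trivial with positive probability, hence almost surely by ergodicity. So (b) holds. By Lemma \ref{lem.image}, $G_\Delta$ is identified with one of the groups $L$ of Theorem \ref{thm.ZCM}. In the affine case, the translations form a nontrivial closed normal subgroup, and the quotient acts transitively on the infinite set $\Proj(\VV)$. This contradicts the normal subgroup property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}, (ii)$\Rightarrow$(i)]
The group $\PGL(\VV)$ is open and has finite index in $\PGammaL(\VV)$, and $G_\Delta$ is open and has finite index in $G$. So the conclusion of Corollary \ref{cor.exception} contradicts (ii).
\end{proof}

\begin{example}\label{ex.JJ}
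Let $G\leq\Sym(\Omega)$ be closed, transitive and oligomorphic, with no algebraicity and weak elimination of imaginaries. Every open subgroup lies between the pointwise and the setwise stabilizer of a finite subset of $\Omega$, and $G$ is topologically simple by an argument of Evans \cite[\S1.2]{BJJ}.

Suppose that $G$ is isomorphic to $S_\infty$ or to $\PGL(\VV)$. Then $G$ acts primitively on a set $\Delta$, namely $\N$ or $\Proj(\VV)$, in which every subset invariant under an open subgroup is finite or cofinite. A point stabilizer is a maximal subgroup, so it is the setwise stabilizer of a nonempty finite set $B\subseteq\Omega$, and $\Delta\cong G\cdot B$. If $|B|\geq2$, the translates of $B$ that contain a given point form an infinite and coinfinite subset of $\Delta$, which is impossible. So $\Delta\cong\Omega$. As there is no algebraicity, the pointwise stabilizer of any finite $F\subseteq\Omega$ is then transitive on $\Omega\setminus F$. Hence $G=\Sym(\Omega)$, and Corollary \ref{cor.simple} recovers \cite[Thm.~1.1]{JJ}.
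\end{example}

\begin{example}\label{ex.new}
Countable $\aleph_0$-categorical structures with isomorphic automorphism groups are bi-interpretable \cite{AZ}. So a structure whose automorphism group is $S_\infty$ or $\PGL_\infty(\F_q)$ is stable. The dichotomy therefore holds for $\Aut(M)$ whenever $M$ is $\aleph_0$-categorical and unstable and $\Aut(M)$ is topologically simple. Here are two examples with algebraicity.
\begin{enumerate}
\item The countable atomless Boolean algebra. Its automorphism group is $\mathrm{Homeo}(2^\N)$, which is simple \cite{An}.
\item The symplectic space of countably infinite dimension over $\F_2$. A nontrivial normal subgroup of its automorphism group $\mathrm{Sp}_\infty(\F_2)$ contains a nontrivial commutator with a transvection. So it meets, and hence contains, the dense simple subgroup $\bigcup_n\mathrm{Sp}_{2n}(\F_2)$.
\end{enumerate}
\end{example}

\begin{remark}
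Subgroups of finite index cannot be left out of the normal subgroup property. Every nontrivial closed normal subgroup of $\Aut(\Q,<)\wr\Z/2\Z$ has finite index, but this group fails the dichotomy because $\Aut(\Q,<)^2$ does.
\end{remark}

\section{Rigidity of ergodic invariant random subgroups}

To prove Theorem \ref{thm.IRS} for the projective groups, we need a lemma on random subgroups of $\VV^k=\VV\otimes\F_q^k$. For $k=1$ and $q$ prime, the invariant random subgroups of this kind are classified in \cite{BGK}. See also \cite{AL} for the IRSs of the countable finitary linear groups.

\begin{lemma}\label{lem.linear}
Let $B$ be a random additive subgroup of $\VV\otimes\F_q^k$ whose law is $\GL(\VV)$-invariant. Almost surely, there is a subspace $K\leq\F_q^k$ such that $B$ is a finite index subgroup of $\VV\otimes K$.
\end{lemma}

\begin{proof}
For $u\in\VV\otimes\F_q^k$, let $K(u)$ be the smallest subspace with $u\in\VV\otimes K(u)$. We fix $u\neq0$ and prove that, almost surely, $u\in B$ implies that $B\cap(\VV\otimes K(u))$ has finite index in $\VV\otimes K(u)$. The lemma then holds with $K=\sum_{u\in B}K(u)$.

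Use a basis of $K(u)$ to identify $\VV\otimes K(u)$ with $\VV^r$. Then $u$ is a linearly independent $r$-tuple. Call a family in $\VV^r$ free if the coordinates of all its members, taken together, are linearly independent. For a free sequence $(u_j)$, the events $\{u_j\in B\}$ are exchangeable. By de Finetti's theorem they have an asymptotic frequency, which is almost surely positive on $\{u_1\in B\}$. Two sequences that together form a free family almost surely have the same frequency.

Choose $(u_j)$ and $(w_j)$ that together form a free family, with $u_1=u$, and let $\theta$ be their frequency. Let $v\in\VV^r$. After discarding finitely many terms, $(u_j-v)$ and $(w_j)$ together form a free family. So almost surely, for every $v$, the sequence $(u_j)$ visits the coset $v+(B\cap\VV^r)$ with frequency $\theta$. On $\{u\in B\}$ there are thus at most $1/\theta$ cosets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.IRS}]
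Suppose that $H$ is an ergodic IRS that is not concentrated on a conjugacy class. The stabilizer of $H$ for the conjugation action is its normalizer $N_G(H)$, which is nontrivial because $G$ is. So Corollary \ref{cor.exception} applies and provides a set $\Delta$. We condition on the event that $N_G(H)$ fixes infinitely many points of $\Delta$. This event is $G_\Delta$-invariant and has positive probability, and on it $H\leq N_G(H)\leq G_\Delta$.

If $G_\Delta=\Sym(\Delta)$, the transposition of two fixed points of $N_G(H)$ commutes with $H$. So it belongs to $N_G(H)$, which is absurd.

Assume now that $\Delta=\Proj(\VV)$ and $\PGL(\VV)\leq G_\Delta\leq\PGammaL(\VV)$. The points with a finite $N_G(H)$-orbit form a projective subspace $\Proj(\WW)$, and by Proposition \ref{prop.minimal} they are almost surely all fixed. By Lemma \ref{lem.linear}, the infinite-dimensional subspace $\WW$ has finite codimension. We condition on the value $k$ of this codimension. Each $h\in H$ has a unique lift to $\GL(\VV)$ that is the identity on $\WW$, and we identify $H$ with the group of these lifts. The elements of $H$ that act trivially on $\VV/\WW$ form a finite index subgroup $1+B$, where $B$ is an additive subgroup of $\Hom(\VV/\WW,\WW)$.

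Choose a uniformly random basis of $(\VV/\WW)^*$. It identifies $\Hom(\VV/\WW,\VV)$ with $\VV\otimes\F_q^k$, and turns $B$ into a random subgroup with a $\GL(\VV)$-invariant law. By Lemma \ref{lem.linear}, $B$ has finite index in some $\VV\otimes K$. The subspace
\[
\WW'=\{w\in\WW\colon w\otimes K\subseteq B\}
\]
then has finite codimension in $\VV$, and $1+\WW'\otimes K$ has finite index in $H$. So $H$ is generated by this subgroup and finitely many elements $h_1,\dots,h_m$.

Each $h_i-1$ vanishes on $\WW$ and has finite rank. Choose a finite-dimensional subspace $\UU$ that contains their images and satisfies $\UU+\WW'=\VV$. Write $\VV=\UU\oplus\WW''$ with $\WW''\subseteq\WW'$. Let $g\in\GL(\VV)$ be the identity on $\UU$ and preserve $\WW''$. Then $(h_i-1)g=h_i-1=g(h_i-1)$, so $g$ commutes with each $h_i$. Moreover $g$ preserves $\WW'$ and acts trivially on $\VV/\WW$, so it normalizes $1+\WW'\otimes K$. Hence $g$ defines an element of $N_G(H)$. But $g$ can be chosen to move a point of $\Proj(\WW'')\subseteq\Proj(\WW)$, a contradiction.
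\end{proof}

\begin{remark}
Some assumption on normal subgroups is needed in Theorem \ref{thm.IRS}. Let $K=(\Z/2\Z)^\N$ and $G=K^\N\rtimes S_\infty$. Let $H=\prod_iH_i$, where the $H_i$ are independent closed subgroups of $K$ with the same diffuse law. This is an ergodic IRS. The countable set $\{H_i\colon i\in\N\}$ is a conjugacy invariant of $H$, so every conjugacy class is null.
\end{remark}

\section{Further discussions}

\paragraph{On Roelcke precompactness.} Theorem \ref{thm.envelope} fails for general non-archimedean groups. The group $\mathrm{PSL}_2(\Q_p)$ contains a nonabelian free lattice $\Gamma$, and its proper open subgroups are compact. Induce an essentially free p.m.p.\ action of $\Gamma/[\Gamma,\Gamma]$ to $\mathrm{PSL}_2(\Q_p)$. The stabilizers are conjugate to $[\Gamma,\Gamma]$. They have infinite covolume, and their envelope is the whole group.

\paragraph{On the non-archimedean assumption.} Theorem \ref{thm.main} does not extend as stated to all Roelcke precompact Polish groups. The group $\Aut([0,1],\mathrm{Leb})^2$ fails the normal subgroup property, but it has no nontrivial p.m.p.\ action \cite{GTW}. For Theorem \ref{thm.envelope} we know of no such obstruction, and we could not settle the following.

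\begin{question}
Does Theorem \ref{thm.envelope} hold for every Roelcke precompact Polish group?
\end{question}

\paragraph{On subgroups of finite covolume.} For the groups that satisfy Theorem \ref{thm.main} (ii), the nontrivial stabilizers of ergodic actions are, up to null sets, closed subgroups of finite covolume. Describing these subgroups is the problem raised in \cite[\S7]{JJ}. It is not addressed here.

\end{document}
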